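\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{stp}[thm]{Setup}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sm}{\setminus}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\im}{im}

\title[Smoothing on covers after one stabilisation]{Smoothing homeomorphisms of $4$-manifolds on covers\\ after one stabilisation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{4-manifolds, $s$-cobordisms, smoothing theory, stabilisation, amenability, property $(\tau)$}

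\begin{document}

\begin{abstract}
We prove that the smooth $s$-cobordism theorem for $4$-manifolds holds on covering spaces after a single stabilisation with $S^2\times S^2$. On every infinite regular cover the stabilised cobordism is a product by a bi-Lipschitz diffeomorphism. If the fundamental group does not have property $(\tau)$, it is already a product on a finite cover. For $4$-manifolds with such a fundamental group and one $S^2\times S^2$ summand, we deduce that the Casson-Sullivan invariant is the only obstruction to a homeomorphism being virtually pseudo-isotopic to a diffeomorphism, and that the Kirby-Siebenmann classification of smooth structures holds in the limit over finite covers. For every infinite fundamental group, we deduce that homeomorphic $4$-manifolds have bi-Lipschitz diffeomorphic universal covers after one stabilisation. We also prove virtual isotopy theorems for surfaces and for diffeomorphisms.
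\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}

Write $H:=S^2\times S^2$. A homeomorphism $f\colon X\to X'$ of compact, smooth $4$-manifolds has a Casson-Sullivan invariant $\cs(f)\in H^3(X,\partial X;\Z/2)$. Freedman-Quinn \cite[\S8.6]{FQ} proved that if $\cs(f)=0$, then $f$ becomes \emph{pseudo-smoothable}, i.e.\ pseudo-isotopic to a diffeomorphism, after a connected-sum with some number of copies of $H$. Their proof gives no bound on that number. In the opposite direction, Galvin \cite[Theorem 1.1]{Gal} proved that for orientable manifolds one copy of $H$ is enough to realise every value of the invariant.

We show that one copy is also enough to smooth a homeomorphism whose invariant vanishes, provided that one passes to a cover. This rests on a theorem about cobordisms. For a $5$-dimensional $s$-cobordism $W$ from $X$ to $X'$, let $W\natural H$ be the cobordism from $X\# H$ to $X'\# H$ obtained by summing with $H\times I$ along an arc.

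\begin{thm}\label{thm:scob}
Let $W$ be a compact, connected, smooth $5$-dimensional $s$-cobordism.
\begin{enumerate}[(i)]
\item Every infinite regular cover of $W\natural H$ is a product, by a diffeomorphism which is bi-Lipschitz for lifted Riemannian metrics.
\item If $\pi_1(W)$ does not have property $(\tau)$, then some finite regular cover of $W\natural H$ is smoothly a product.
\end{enumerate}
\end{thm}

Property $(\tau)$ is recalled in Definition~\ref{dfn:tau}. It fails whenever a subgroup of finite index maps onto $\Z$, so part (ii) applies as soon as some finite cover of $W$ has positive first Betti number. Neither part assumes that the fundamental group is good in the sense of Freedman-Quinn.

We first give the consequences of part (i). A pseudo-isotopy $F$ between maps of covers is \emph{bounded} if the tracks $F(\{x\}\times I)$ have uniformly bounded diameter.

\begin{thm}\label{thm:infinite}
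Let $f\colon X\to X'$ be a homeomorphism of compact, connected, smooth $4$-manifolds with $\cs(f)=0$. Then the lift of $f\#\Id\colon X\# H\to X'\# H$ to any infinite regular cover is boundedly pseudo-isotopic to a bi-Lipschitz diffeomorphism.
\end{thm}

Wall's stabilisation problem asks whether homeomorphic closed, oriented $4$-manifolds become diffeomorphic after one stabilisation. Together with Galvin's theorem, Theorem~\ref{thm:infinite} gives a positive answer on the universal cover, for every infinite fundamental group and without assuming orientability.

\begin{cor}\label{cor:universal}
Let $X$ and $X'$ be homeomorphic compact, connected, smooth $4$-manifolds with infinite fundamental group. Then the universal covers of $X\# H$ and $X'\# H$ are bi-Lipschitz diffeomorphic.
\end{cor}

\begin{rmk}
The substance of these statements lies in the uniform bounds. An infinite cover of $X\# H$ contains infinitely many copies of $H$, but only one for each fundamental domain, whereas the stable theorem asks for an uncontrolled number in each fundamental domain. If the deck group is amenable, this density cannot be increased by moving the summands a bounded distance.
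\end{rmk}

Part (ii) leads to a complete criterion. Here the homeomorphism is not stabilised, and it need not respect any connected-sum decomposition. We say that a smooth $4$-manifold \emph{has an $H$-summand} if it is diffeomorphic to $X_0\# H$ for some $X_0$.

\begin{thm}\label{thm:virtual}
Let $X$ and $X'$ be compact, connected, smooth $4$-manifolds, each with an $H$-summand, and suppose that $\pi_1(X)$ does not have property $(\tau)$. Then a homeomorphism $f\colon X\to X'$ lifts to a pseudo-smoothable homeomorphism of some finite covers if and only if $\cs(f)$ pulls back to zero on some finite cover of $X$.
\end{thm}

\begin{cor}\label{cor:abelian}
In the setting of Theorem~\ref{thm:virtual}, if $\pi_1(X)\cong\Z^m$ with $m\geq 2$, then every homeomorphism $X\to X'$ lifts to a pseudo-smoothable homeomorphism of some finite covers.
\end{cor}

In dimension five, Kirby-Siebenmann \cite[Essay IV]{KS} classify the smooth structures on a smooth manifold by its third cohomology with $\Z/2$-coefficients. We obtain the same classification in dimension four, in the limit over finite covers. Let $\mathcal{S}_H(X)$ be the set of pseudo-isotopy classes of smooth structures on $X$ which agree with the given one near $\partial X$ and have an $H$-summand.

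\begin{thm}\label{thm:structures}
Let $X$ be a compact, connected, smooth, orientable $4$-manifold with an $H$-summand, such that $\pi_1(X)$ does not have property $(\tau)$. Then the Casson-Sullivan invariant induces a bijection
\[
\varinjlim \mathcal{S}_H(\wt X)\longrightarrow \varinjlim H^3(\wt X,\partial\wt X;\Z/2),
\]
where the limits are taken over the connected, based, finite covers $\wt X\to X$.
\end{thm}

The same method applies to isotopy. Below, connected-sums are taken away from the surfaces.

\begin{thm}\label{thm:isotopy}
Let $X$ be a compact, connected, smooth, orientable $4$-manifold such that $\pi_1(X)$ does not have property $(\tau)$.
\begin{enumerate}[(i)]
\item Let $\Sigma_1,\Sigma_2\subset X$ be compact, smoothly, properly embedded surfaces which are smoothly isotopic in $X\# cH$ for some $c$. Then their preimages are smoothly isotopic in some finite cover of $X\# H$.
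\item Let $f\colon X\to X$ be a diffeomorphism which is the identity near $\partial X$ and near a ball. If $f\#\Id_{cH}$ is smoothly isotopic to the identity for some $c$, then so is a lift of $f\#\Id_H$ to some finite cover of $X\# H$.
\end{enumerate}
\end{thm}

We make two remarks on the scope of these theorems.

\begin{rmk}\label{rmk:sharp}
The summand cannot be omitted from Theorem~\ref{thm:virtual}. The $K3$ surface contains three disjoint nuclei \cite{GM}. Let $X$ be its fibre sum with $T^2\times T^2$ along the fibre of the first nucleus, so that $\pi_1(X)\cong\Z^2$. Let $X'$ be the result of knot surgery with the trefoil on the fibre of the second. Freedman's classification gives a homeomorphism $X\to X'$ which is the identity outside this simply-connected nucleus, so its Casson-Sullivan invariant vanishes. But the knot surgery formula \cite{FS} shows that an $n$-fold cover of $X'$ has $3^n$ times as many Seiberg-Witten basic classes as the corresponding cover of $X$, which has at least one.
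\end{rmk}

\begin{rmk}
We do not settle Wall's problem itself, and we prove nothing for finite fundamental groups. Indeed, the conclusion of Theorem~\ref{thm:scob}(ii) fails for the trivial group, by Kang's examples with boundary \cite{Kang}. We do not know whether it holds for infinite residually finite groups with property $(\tau)$. Our results on homeomorphisms produce pseudo-isotopies, not isotopies.
\end{rmk}

\subsection{Background}

\subsubsection{The number of stabilisations}
Donaldson \cite{Don} showed that smooth $h$-cobordisms of simply-connected $4$-manifolds need not be products. The stable theory begins with Wall \cite{Wall}. The stable $s$-cobordism theorem is due to Lawson and Quinn \cite{Law,Qui83}, and Gompf \cite{Gom} proved that homeomorphic orientable $4$-manifolds are stably diffeomorphic.

One stabilisation is known to suffice for many constructions of exotic manifolds \cite{BS}, and for homologous, non-characteristic surfaces of equal genus with simply-connected complements \cite{AKMRS}. It does not suffice in general for diffeomorphisms \cite{Lin}, for manifolds with boundary \cite{Kang}, or for surfaces in such manifolds \cite{HKM}. Nicholson \cite{Nic} has recently constructed stably diffeomorphic closed $4$-manifolds which need arbitrarily many stabilisations; these are not homotopy equivalent. In the topological category there are bounds depending only on the fundamental group, when it is finite or polycyclic-by-finite \cite{HK,CS,Khan}. Their proofs use the disc embedding theorem, which is false smoothly.

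\subsubsection{The geometry of covers}
The idea of redistributing connected-summands over a non-amenable cover, moving each a bounded distance, is due to Block-Weinberger and Attie-Block-Weinberger \cite{BW,ABW}. The non-amenable case of Theorem~\ref{thm:scob}(i) is a direct combination of their idea with the stable $s$-cobordism theorem. The use of small cuts in finite Cayley graphs, and of property $(\tau)$, to simplify finite covers goes back to Lackenby's work on $3$-manifolds \cite{Lac}.

For amenable and finite deck groups there are too few summands to go round, and we use each of them many times. We spend a small proportion of them on cancelling the handles along a system of thin walls. This splits the cobordism into finitely many successive cobordisms, each with sparse handles. Every one of these contains all of the summands, so the unspent ones can be placed afresh for each.

\subsection{Outline}
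Section~\ref{sec:schedules} constructs the walls, using only group theory. In Section~\ref{sec:scob} we prove Theorem~\ref{thm:scob}. Section~\ref{sec:homeos} deduces Theorems~\ref{thm:infinite} and~\ref{thm:virtual} and their corollaries. We prove Theorem~\ref{thm:isotopy} in Section~\ref{sec:isotopy} and Theorem~\ref{thm:structures} in Section~\ref{sec:structures}.

\subsection{Notation}
We write $cH$ for the connected-sum of $c$ copies of $H$, and $H^\circ$ for $H$ with an open ball removed. A reflection of $\partial H^\circ$ extends over $H^\circ$, so sums with $H$ do not depend on orientations. We set $[c]:=\{1,\dots,c\}$. Covers are connected.

Homeomorphisms of smooth $4$-manifolds are assumed to be diffeomorphisms near the boundary, and (pseudo-)isotopies are stationary near the boundary. To form $f\#\Id$ we assume that $f$ is also a diffeomorphism near the ball used for the sum, which can be arranged by an isotopy \cite[\S8.1]{FQ}. A cobordism from $X$ comes with a product structure over $\partial X$, and it \emph{is a product} if this extends to a diffeomorphism with $X\times I$ which is the identity on $X$.

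\section{Schedules in groups}\label{sec:schedules}

Let $G$ be a finitely generated group, with a left-invariant word metric. Throughout, $T$ denotes a finite symmetric generating set which contains the identity. A map $\iota$ from a subset of $G\times[c]$ to $G$ is \emph{bounded} if the distance from $x$ to $\iota(x,i)$ is bounded.

\begin{dfn}\label{dfn:schedule}
A \emph{$(T,c)$-schedule} in $G$ is a finite partition $G=U\sqcup C_1\sqcup\dots\sqcup C_r$ such that:
\begin{enumerate}
\item[(S1)] $C_jT\subset C_j\cup U$ for every $j$;
\item[(S2)] there is a bounded injection $\iota\colon UT^2\times[c]\to G$ which, for every $j$, extends to a bounded injection $\iota_j\colon (UT^2\cup C_j)\times[c]\to G$.
\end{enumerate}
\end{dfn}

One should think of $U$ as the walls, and of $\iota_j(x,i)$ as the place from which $x$ borrows its $i$th summand during the $j$th step. If $G$ is finite, then (S2) just says that $c|UT^2\cup C_j|\leq|G|$ for every $j$.

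\subsection{Infinite groups}

\begin{prop}\label{prop:infinite}
An infinite, finitely generated group has a $(T,c)$-schedule for all $T$ and $c$.
\end{prop}

\begin{proof}
Suppose that $G$ is not amenable. By F{\o}lner's criterion there is $\lambda>1$ with $|FT|\geq\lambda|F|$ for all finite $F\subset G$. Choose $k$ with $\lambda^k\geq c$, so that $|FT^k|\geq c|F|$. Hall's marriage theorem for locally finite graphs gives an injection $G\times[c]\to G$ sending $(x,i)$ into $xT^k$. Thus we may take $U=\emptyset$ and $C_1=G$.

Suppose that $G$ is amenable. By the tiling theorem of Downarowicz-Huczek-Zhang \cite{DHZ}, we can partition $G$ into left translates of finitely many finite sets, each as nearly right-invariant as we please. So we may assume that every tile $F$ satisfies
\[
|\{y\in F\mid yT^3\not\subset F\}|\leq |F|/2c.
\]
Let $U$ be the set of $x$ such that $xT$ meets more than one tile. If $y\in UT^2$, then $yT^3$ meets more than one tile, and hence $|UT^2\cap F|\leq|F|/2c$. We can therefore define $\iota$ tile by tile, mapping $(UT^2\cap F)\times[c]$ injectively into $F$. Every tile then contains a point of $R:=G\sm\im\iota$.

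The tiles have bounded diameter and $G$ is infinite. So there is $\rho$ such that every ball of radius $\rho$ contains at least $c\max_F|F|$ points of $R$. Colour the tiles with finitely many colours $1,\dots,r$ so that distinct tiles of one colour are more than $2\rho$ apart. Let $C_j$ be the union of the sets $F\sm U$ for $F$ of colour $j$. Then (S1) holds by the definition of $U$. To define $\iota_j$, map $(F\sm UT^2)\times[c]$, for each $F$ of colour $j$, injectively into the part of $R$ in a ball of radius $\rho$ centred in $F$. These balls are disjoint, so (S2) holds.
\end{proof}

\subsection{Finite quotients}

\begin{dfn}\label{dfn:tau}
A group $\pi$ generated by $T$ has \emph{property $(\tau)$} if there is $\eta>0$ such that, for every finite quotient $G$ of $\pi$ and every $A\subset G$ with $0<|A|\leq|G|/2$, some $t\in T$ satisfies $|At\mathbin{\triangle}A|>\eta|A|$.
\end{dfn}

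This does not depend on $T$, and it holds for $\pi$ if and only if it holds for any given subgroup of finite index; see \cite{LZ} and \cite[\S4.3]{Lub}. A group without $(\tau)$ has arbitrarily large finite quotients. We continue to write $T$ for the image of $T$ in a quotient.

\begin{prop}\label{prop:finite}
If $\pi$ does not have property $(\tau)$, then for all $T\subset\pi$ and $c$ some finite quotient of $\pi$ has a $(T,c)$-schedule.
\end{prop}

\begin{proof}
Choose, in this order, $\varepsilon>0$, a positive integer $k$ and $\eta>0$ such that
\[
c\varepsilon(|T|^2+1)\leq1,\qquad 2/k\leq\varepsilon^2,\qquad \eta\leq 1/(3k),\qquad 4k^2|T|\eta\leq\varepsilon.
\]
There is a finite quotient $G$, of order $n$, and a subset $A$ of size $\alpha n$ with $0<\alpha\leq 1/2$, such that $|At\mathbin{\triangle}A|\leq\eta|A|$ for all $t\in T$. We will cut $G$ along random translates of $A$.

Define a left-invariant pseudo-metric on $G$ by
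\[
d(x,y):=|Ax^{-1}\mathbin{\triangle}Ay^{-1}|/|A|.
\]
Then $d(x,xt)\leq\eta$ for $t\in T$. The average of $d(1,y)$ over $y\in G$ is $2(1-\alpha)\geq1$. Along a path in the Cayley graph from $1$ to a point $y$ with $d(1,y)\geq1$, we therefore find $x_0,\dots,x_{k-1}$ with $i/k\leq d(1,x_i)\leq i/k+\eta$. The open $d$-balls of radius $1/(3k)$ about these points are disjoint. All balls of this radius have the same cardinality, so each has at most $n/k$ elements.

Let $m:=\lceil 3k^2/\alpha\rceil$, so that $m\alpha\leq4k^2$. Choose $g_1,\dots,g_m\in G$ independently and uniformly. Partition $G$ into \emph{atoms}, with two elements in the same atom when they belong to exactly the same sets $g_iA$. Since $x\in gA$ if and only if $g^{-1}\in Ax^{-1}$, a random translate of $A$ separates $x$ from $y$ with probability $\alpha d(x,y)$. The expected number of ordered pairs lying in a common atom is therefore at most
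\[
\frac{n^2}{k}+n^2\Bigl(1-\frac{\alpha}{3k}\Bigr)^m\leq n^2\Bigl(\frac1k+e^{-k}\Bigr)\leq\varepsilon^2n^2.
\]
So we can fix the $g_i$ such that every atom has at most $\varepsilon n$ elements.

Let $U$ be the set of $x$ such that $xT$ meets more than one atom. For given $i$ and $t\in T$, the set $g_iA$ separates $x$ from $xt$ for at most $\eta\alpha n$ elements $x$. Hence $|U|\leq m|T|\eta\alpha n\leq\varepsilon n$. Let the $C_j$ be the atoms with $U$ removed. Then (S1) holds, and so does (S2), because
\[
c|UT^2\cup C_j|\leq c\varepsilon(|T|^2+1)n\leq n.\qedhere
\]
\end{proof}

\section{The $s$-cobordism theorem on covers}\label{sec:scob}

\subsection{The stable $s$-cobordism theorem}

Let $M$ be a smooth $4$-manifold, and let $A$ and $B$ each be a locally finite union of disjoint framed $2$-spheres in its interior, with $A$ transverse to $B$. Let $W(M;A,B)$ be obtained from $M\times[-1,1]$ by attaching $3$-handles along $A\times\{-1\}$ and $B\times\{1\}$. Read from bottom to top, this cobordism consists of $2$-handles with belt spheres $A$, followed by $3$-handles with attaching spheres $B$.

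We need the stable $s$-cobordism theorem in the form in which it is proved.

\begin{thm}[{\cite{Qui83}, \cite[\S7.1, \S8.6]{FQ}}]\label{thm:stable}
A compact, connected, smooth $5$-dimensional $s$-cobordism $W$ is diffeomorphic to some $W(M;A,B)$ with $\pi_1(M)\cong\pi_1(W)$, $A=A_1\sqcup\dots\sqcup A_m$ and $B=B_1\sqcup\dots\sqcup B_m$, such that the following holds for some $c\geq1$. Apart from one distinguished point in each $A_k\cap B_k$, the points of $A\cap B$ are paired in $M\# cH$ by disjoint, smoothly embedded, framed Whitney discs whose interiors miss $A\cup B$.
\end{thm}

Indeed, the proof of the topological $s$-cobordism theorem produces framed, immersed Whitney discs with disjointly embedded boundaries and with interiors missing $A\cup B$. That part of the proof is smooth and places no condition on the fundamental group; see also \cite[Chapter 20]{DET}. Each double point of the discs is then removed by the Norman trick, at the cost of one copy of $H$.

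Any two arcs joining the ends of an $s$-cobordism are isotopic through such arcs. Hence $W\natural H$ is well defined up to diffeomorphism, and it is diffeomorphic to $W(M\# H;A,B)$.

\subsection{Uniform diffeomorphisms}

Start from a regular cover of a compact manifold, with deck group $G$. Each manifold below is obtained from such a cover by finitely many \emph{rounds} of changes, such as sums, surgeries or handle attachments. The changes in one round take place in disjoint compact regions. Up to deck transformations, only finitely many regions occur, with finitely many possibilities for their contents before and after the change.

A manifold built in this way has a Riemannian metric, well defined up to bi-Lipschitz equivalence, and a map to $G$, well defined up to bounded distance. We call a diffeomorphism \emph{uniform} if it is bi-Lipschitz and commutes with the maps to $G$ up to bounded distance. By compactness, a diffeomorphism which is carried out in finitely many rounds is uniform. A cobordism is a \emph{uniform product} if it is a product by a uniform diffeomorphism. This property is preserved by uniform diffeomorphisms of cobordisms, and by stacking finitely many cobordisms. When $G$ is finite, the word `uniform' can be ignored.

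We use three standard operations on $W(M;A,B)$.
\begin{enumerate}[(a)]
\item Whitney moves along disjoint, embedded, framed discs with interiors missing $A\cup B$ change $B$ by an isotopy. So they do not change the cobordism.
\item Suppose that $A=A^0\sqcup\dots\sqcup A^r$ and $B=B^0\sqcup\dots\sqcup B^r$, with the sets $A^j\cup B^j$ pairwise disjoint. The $3$-handles along $B^j$ can then be pushed off the $2$-handles belonging to $A^i$ for $i\neq j$, and the handles can be attached in order of increasing $j$. This expresses the cobordism as a stack of the cobordisms $V_j:=W(M_j;A^j,B^j)$, where $M_j$ is the result of surgery on $M$ along $B^i$ for $i<j$ and along $A^i$ for $i>j$.
\item If the components of $A$ and $B$ are matched in pairs, with partners meeting once and no other intersections, then the handles cancel and the cobordism is a product.
\end{enumerate}
Each operation is performed in a neighbourhood of an individual disc, handle or pair of handles. In our applications these have finitely many local configurations up to deck transformations, so the resulting diffeomorphisms are uniform.

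\subsection{Moving summands}

\begin{stp}\label{stp:cover}
Take $W=W(M;A,B)$, $c$ and the Whitney discs from Theorem~\ref{thm:stable}, and let $\pi:=\pi_1(M)$. Let $D_1,\dots,D_c\subset M\sm(A\cup B)$ be the disjoint balls used to form $M\# cH$. Choose a further ball $D_0$, disjoint from these, from $A\cup B$ and from the discs.

In the universal cover of $M\# cH$, choose one lift of each sphere, of each disc, of each summand and of $D_0$. Make the lifts of $A_k$ and $B_k$ meet in a lift of their distinguished point. We say that the translates of these objects by $x\in\pi$ are \emph{at site $x$}. By compactness, we can choose $T\subset\pi$ such that
\begin{equation}\label{eq:local}
\text{an object at site $x$ meets an object at site $y$ only if $y\in xT$.}
\end{equation}

Let $G$ be a quotient of $\pi$, with corresponding cover $\wt M$, and let $\wt A,\wt B$ be the preimages of $A,B$. The sites are now indexed by $G$, and \eqref{eq:local} still holds. We call the lift of $D_i$ at site $x$ the \emph{slot} $(x,i)$. For a set $\Omega$ of slots, let $\wt M(\Omega)$ be obtained by summing with $H$ at each slot in $\Omega$. A lifted disc is \emph{present} in $\wt M(\Omega)$ if all the slots which it enters belong to $\Omega$.
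\end{stp}

\begin{lem}\label{lem:move}
Let $\Lambda\subset G\times[c]$ be disjoint from $\Omega$, and let $\kappa\colon\Lambda\to G$ be a bounded injection such that $\Lambda':=\kappa(\Lambda)\times\{0\}$ is contained in $\Omega$. Then there is a uniform diffeomorphism
\[
\wt M(\Omega)\longrightarrow\wt M\bigl((\Omega\sm\Lambda')\cup\Lambda\bigr)
\]
which is the identity near the boundary, near $\wt A\cup\wt B$, and near every disc present in $\wt M(\Omega)$.
\end{lem}

\begin{proof}
Only finitely many pairs $(x^{-1}\kappa(x,i),i)$ occur. For each such pair $(g,i)$, choose an embedded arc in the interior of $\wt M$ from the slot $(g,0)$ to the slot $(1,i)$. By general position, we may assume that it misses all other slots, all lifted spheres and all lifted discs.

A thin regular neighbourhood of the arc and the two slots is a ball $E$. It meets no sphere, no other slot, and no disc except those which enter $(1,i)$. The sums of $E$ with $H$ at the two slots are diffeomorphic by a map which is the identity near $\partial E$. The translate of this map by $x$ moves the summand at $(\kappa(x,i),0)$ to $(x,i)$. Its support misses the discs present in $\wt M(\Omega)$, since these enter no slot of $\Lambda$.

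Each of the translated balls meets a bounded number of the others. So they can be divided into finitely many families of disjoint balls, and we perform the moves one family at a time.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:scob}}

\begin{prop}\label{prop:product}
In Setup~\ref{stp:cover}, suppose that $G$ has a $(T,c)$-schedule. Then the cover of $W\natural H$ with deck group $G$ is a uniform product.
\end{prop}

\begin{proof}
The cover in question is $W(\wt M(G\times\{0\});\wt A,\wt B)$. Let $U$, $C_j$, $\iota$ and $\iota_j$ be as in Definition~\ref{dfn:schedule}. Applying Lemma~\ref{lem:move} to $\iota$, we may replace the middle level by $\wt M(\Omega)$, where
\[
\Omega:=(UT^2\times[c])\cup\bigl((G\sm\im\iota)\times\{0\}\bigr).
\]
By \eqref{eq:local}, all the discs at sites in $UT$ are present. Perform Whitney moves on $\wt B$ along these discs, and call the result $B'$. The moves create no new intersections with $\wt A$. They do not disturb the unused discs, since all the lifted discs are disjoint.

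Let $A^0\subset\wt A$ and $B^0\subset B'$ consist of the spheres at sites in $U$. For $j\geq1$, let $A^j$ and $B^j$ consist of those at sites in $C_j$. Every disc which meets a sphere at a site in $U$ has been used. So each sphere of $A^0\cup B^0$ now meets only its partner, in the distinguished point. By (S1) and \eqref{eq:local}, a sphere at a site in $C_j$ cannot meet one at a site in $C_i$ with $i\neq j$. Thus the sets $A^j\cup B^j$, for $0\leq j\leq r$, are pairwise disjoint. By (b), our cobordism is a stack of cobordisms $V_0,\dots,V_r$, and by (c), $V_0$ is a uniform product.

Fix $j\geq1$. The points of $A^j\cap B^j$ which are not distinguished are paired by unused discs. These are at sites in $C_jT\sm UT\subset C_j$, so they enter only slots at sites in $C_jT\subset C_j\cup U$. The map $\iota_j$ takes $\Lambda:=(C_j\sm UT^2)\times[c]$ into $G\sm\im\iota$. So Lemma~\ref{lem:move} gives a uniform diffeomorphism
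\[
\wt M(\Omega)\longrightarrow\wt M(\Omega_j),\qquad\text{where }\Omega_j\supset(UT^2\cup C_j)\times[c].
\]
Provided that the earlier Whitney moves were made in thin enough neighbourhoods of their discs, this diffeomorphism is the identity near $\wt A\cup B'$. There are only finitely many conditions on the thinness. It therefore induces a uniform diffeomorphism from $V_j$ to the cobordism defined in the same way using $\wt M(\Omega_j)$.

All the discs needed for $A^j\cap B^j$ are present in $\wt M(\Omega_j)$. They miss the spheres $A^i$ and $B^i$ with $i\neq j$, and so they survive in the middle level of this cobordism. By (a) and (c), it is a uniform product. Hence every $V_j$ is a uniform product, and so is their stack.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scob}]
The number $c$ and the set $T$ in Setup~\ref{stp:cover} were chosen before the quotient $G$. So part (i) follows from Propositions~\ref{prop:infinite} and~\ref{prop:product}, and part (ii) from Propositions~\ref{prop:finite} and~\ref{prop:product}.
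\end{proof}

\section{Smoothing homeomorphisms}\label{sec:homeos}

\subsection{Mapping cylinders}

By definition, $\cs(f)$ is the Kirby-Siebenmann obstruction to smoothing the mapping cylinder of $f$ relative to its boundary, regarded as a class in $H^3(X,\partial X;\Z/2)$. We use the following properties; see \cite[\S2]{Gal} and \cite[\S2.1]{GOP}.
\begin{enumerate}[(1)]
\item The invariant vanishes on pseudo-smoothable homeomorphisms.
\item We have $\cs(g\circ f)=\cs(f)+f^*\cs(g)$.
\item We have $\cs(f\#\Id)=0$ if and only if $\cs(f)=0$.
\item The invariant is natural for covering maps. If $f$ is a diffeomorphism outside a compact subset of an open set $O\subset X\sm\partial X$, then $\cs(f)$ comes from $H^3_c(O;\Z/2)$.
\end{enumerate}
Property (4) holds because $\cs(f)$ is the difference class of two lifts of the stable tangent microbundle to $BO$.

\begin{prop}\label{prop:homeo}
Let $f\colon X\to X'$ be a homeomorphism of compact, connected, smooth $4$-manifolds with $\cs(f)=0$. Then there are $T\subset\pi_1(X)$ and $c$ with the following property. If a quotient $G$ of $\pi_1(X)$ has a $(T,c)$-schedule, then the lift of $f\#\Id_H$ to the corresponding covers is boundedly pseudo-isotopic to a bi-Lipschitz diffeomorphism.
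\end{prop}

\begin{proof}
Let $D\subset X$ be the ball used to form $f\#\Id$. Identify the mapping cylinder of $f$ with $X\times I$. It is smooth near its boundary and near $D\times I$. The obstruction to extending this smooth structure lies in $H^3(X,\partial X\cup D;\Z/2)\cong H^3(X,\partial X;\Z/2)$, and it is $\cs(f)=0$. By \cite[Essay IV]{KS} the structure extends, giving a smooth cobordism $W$ from $X$ to $X'$. It is an $s$-cobordism, by the topological invariance of Whitehead torsion. If $W\natural H$ is formed along $D\times I$, then its underlying topological manifold is the mapping cylinder of $f\#\Id$.

Take $T$ and $c$ from Setup~\ref{stp:cover}. Let $\wt W$ be the cover of $W\natural H$ with deck group $G$, with ends $Y$ and $Y'$, and let $\wt f\colon Y\to Y'$ be the lift of $f\#\Id$. The mapping cylinder coordinates lift to a homeomorphism $\Theta\colon Y\times I\to\wt W$ with bounded tracks, which restricts to the identity at $0$ and to $\wt f$ at $1$. Proposition~\ref{prop:product} gives a uniform diffeomorphism $\Psi\colon\wt W\to Y\times I$ which is the identity on $Y$. The map $g:=(\Psi|_{Y'})^{-1}\colon Y\to Y'$ is a bi-Lipschitz diffeomorphism, and $(g\times\Id)\circ\Psi\circ\Theta$ is a bounded pseudo-isotopy from $g$ to $\wt f$.
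\end{proof}

\subsection{Proofs of Theorem~\ref{thm:infinite} and Corollary~\ref{cor:universal}}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Combine Propositions~\ref{prop:infinite} and~\ref{prop:homeo}.
\end{proof}

For the corollary we need to find a homeomorphism whose invariant vanishes.

\begin{thm}[{Galvin \cite[Theorem 1.1]{Gal}}]\label{thm:galvin}
If $Z$ and $Z'$ are homeomorphic compact, connected, smooth, orientable $4$-manifolds, then every class in $H^3(Z\# H,\partial Z;\Z/2)$ is the Casson-Sullivan invariant of a homeomorphism $Z\# H\to Z'\# H$.
\end{thm}

\begin{proof}[Proof of Corollary~\ref{cor:universal}]
If $\pi_1(X)$ has no subgroup of index two, then $H^3(X,\partial X;\Z/2)\cong H_1(X;\Z/2)=0$. So Theorem~\ref{thm:infinite} applies to any homeomorphism $X\to X'$.

Otherwise $X$ has an orientable double cover $Z$. Let $Z'$ be the corresponding cover of $X'$. The associated double covers of $X\# H$ and $X'\# H$ are $(Z\# H)\# H$ and $(Z'\# H)\# H$. Theorem~\ref{thm:galvin} gives a homeomorphism $f\colon Z\# H\to Z'\# H$ with $\cs(f)=0$. Now apply Theorem~\ref{thm:infinite} to $f$ and the universal cover.
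\end{proof}

\subsection{Proofs of Theorem~\ref{thm:virtual} and Corollary~\ref{cor:abelian}}

Say that a homeomorphism $f\colon X\to X'$ \emph{respects a summand} if there is a smooth embedding $e\colon H^\circ\to X\sm\partial X$ such that $f\circ e$ is a smooth embedding. After shrinking $e$ along a collar, such an $f$ has the form $f_0\#\Id_H$. A general homeomorphism need not respect a summand, but on a finite cover it factors into two which do.

\begin{lem}\label{lem:factor}
Let $f\colon X\to X'$ be as in Theorem~\ref{thm:virtual}. Then $f$ has a lift $\wt f\colon\wt X\to\wt X'$ to finite covers for which there is a homeomorphism $\sigma$ of $\wt X$ with the following properties: it acts trivially on $\pi_1(\wt X)$, it has $\cs(\sigma)=0$, and both $\sigma^{-1}$ and $\wt f\circ\sigma$ respect a summand.
\end{lem}

\begin{proof}
Passing to a cover, we may assume that $X$ is oriented. Choose smooth embeddings $e\colon H^\circ\to X$ and $e'\colon H^\circ\to X'$, in the interiors, such that $e$ and $u:=f^{-1}\circ e'$ preserve orientation. In any cover, a lift of $u$ meets a bounded number of lifts of $e$, and the bound does not depend on the cover. So in a finite cover $\wt X$ of large degree, there are lifts $e_1,e_2$ of $e$ and $u_1$ of $u$ with pairwise disjoint images.

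In the connected topological manifold $\wt X\sm\im e_2$, replace the images of $e_1$ and $u_1$ by parametrised $4$-balls. These balls are locally flat and positively oriented. By the annulus theorem in dimension four and the resulting uniqueness of embedded balls \cite{Qui82}, they lie in a common chart $\R^4$ as two translates of the unit ball. A compactly supported homeomorphism of this chart interchanges them, respecting the parametrisations.

Putting the summands back, we obtain a homeomorphism $\sigma$ of $\wt X$ with $\sigma\circ e_1=u_1$. It has compact support in a simply-connected open set $O$ which misses $\im e_2$. So $\sigma$ acts trivially on $\pi_1$. Since $H^3_c(O;\Z/2)\cong H_1(O;\Z/2)=0$, property (4) gives $\cs(\sigma)=0$. Finally $\sigma^{-1}\circ e_2=e_2$, and $\wt f\circ\sigma\circ e_1$ is a lift of $e'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:virtual}]
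The condition is necessary by (1) and (4). For the converse, note that the hypotheses pass to finite covers. So we may assume that $\cs(f)=0$ and, by Lemma~\ref{lem:factor}, that $f=(f\circ\sigma)\circ\sigma^{-1}$ with $\sigma$ as in that lemma. Both factors have vanishing invariant, by (2). So by (3), each has the form $f_0\#\Id_H$ with $\cs(f_0)=0$.

By Propositions~\ref{prop:finite} and~\ref{prop:homeo}, each factor has a pseudo-smoothable lift to a finite regular cover. Pseudo-isotopies lift to further covers, and $\sigma$ preserves every subgroup of $\pi_1(X)$. So on a common finite cover both factors are pseudo-smoothable, and hence so is their composite.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:abelian}]
Under Poincar\'e duality, pulling back $H^3(X,\partial X;\Z/2)$ to a finite cover corresponds to the transfer on $H_1(-;\Z/2)$. The transfer from $\Z^m$ to the subgroup $2\Z^m$ sends $x$ to $2^mx=2^{m-1}(2x)$. This is zero modulo two when $m\geq2$, so Theorem~\ref{thm:virtual} applies.
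\end{proof}

\section{An application to isotopy of surfaces and diffeomorphisms}\label{sec:isotopy}

To prove Theorem~\ref{thm:isotopy} we lift the given stable isotopy to a cover and run it in stages: first over the walls, and then over one set $C_j$ at a time. Each stage involves only a few of the summands.

\subsection{Running an isotopy in stages}\label{sbs:stages}

Let $\psi$ be a diffeomorphism of $X\# cH$ which is smoothly isotopic to the identity, where $c\geq1$. By the fragmentation lemma \cite[Chapter 2]{Ban}, we can write $\psi=\psi^1_1\circ\dots\circ\psi^l_1$. Here each $\psi^k_s$, for $s\in[0,1]$, is a smooth isotopy which starts at the identity and has compact support in a coordinate ball $O_k$. Choose lifts of the $O_k$ and of the summands to the universal cover. We use sites, slots and the notation $\wt X(\Omega)$ as in Setup~\ref{stp:cover}.

Let $G$ be a quotient of $\pi:=\pi_1(X)$, and let $\theta\colon G\to[0,1]$ be a function. Define a diffeomorphism of $\wt X(G\times[c])$ by
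\[
\Psi_\theta:=\Psi^1_\theta\circ\dots\circ\Psi^l_\theta,
\]
where $\Psi^k_\theta$ acts as $\psi^k_{\theta(y)}$ on the lift of $O_k$ at site $y$, and as the identity elsewhere. Then $\Psi_0$ is the identity and $\wt\psi:=\Psi_1$ is a lift of $\psi$.

\begin{lem}\label{lem:local}
There is $T\subset\pi$, independent of $G$, such that near the summands at site $x$ the maps $\Psi_\theta$ and $\Psi_\theta^{-1}$ depend only on $\theta|_{xT}$.
\end{lem}

\begin{proof}
By equivariance, it suffices to treat $G=\pi$ and $x=1$. A compact set meets only finitely many lifts of the support of the isotopy $\psi^k_s$. Its image under $(\Psi^k_\theta)^{\pm1}$ lies in its union with those lifts, which is compact and independent of $\theta$. Apply this $l$ times, starting from a compact neighbourhood of the summands, and let $T$ contain all the sites which occur.
\end{proof}

By Proposition~\ref{prop:finite}, we can choose a finite quotient $G$, of order $n$, with a $(T,2c)$-schedule. Set
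\[
E_0:=UT,\qquad E_j:=UT\cup C_j\quad(j\geq1),\qquad Z_j:=\wt X(E_j\times[c]),\qquad N:=n-c|E_0|.
\]
Then $2c|E_j|\leq n$. In particular $E_j\neq G$, and $Z_j$ is obtained from $Z_0$ by at most $N$ stabilisations.

Let $\theta_{-1}:=0$. For $0\leq j\leq r$, let $\theta_j$ be the indicator function of $U\cup C_1\cup\dots\cup C_j$, so that $\theta_r=1$. By the \emph{$j$th stage} we mean the linear path from $\theta_{j-1}$ to $\theta_j$. If $x\notin E_0$, then $xT$ misses $U$, and so by (S1) it lies in a single $C_i$. Lemma~\ref{lem:local} therefore gives the following.

\begin{lem}\label{lem:stage}
If $x\notin E_j$, then near the summands at site $x$ the maps $\Psi_\theta^{\pm1}$ are constant during the $j$th stage, and are equal either to the identity or to $\wt\psi^{\pm1}$. At the ends of the stages this description of $\Psi_\theta^{\pm1}$ holds for all $x\notin E_0$.\qed
\end{lem}

\subsection{Surfaces}

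\begin{proof}[Proof of Theorem~\ref{thm:isotopy}(i)]
We begin with two observations. The complement of finitely many smooth surfaces in a connected $4$-manifold is connected. So whether two surfaces are isotopic after $k$ stabilisations does not depend on where the sums are taken. Also, the track of a smooth isotopy of surfaces misses some ball. So surfaces which are isotopic after $k$ stabilisations are isotopic after any larger number.

By isotopy extension, there is a diffeomorphism $\psi$ of $X\# cH$, isotopic to the identity, with $\psi(\Sigma_1)=\Sigma_2$. Apply Section~\ref{sbs:stages} to $\psi$. The preimages $\wt\Sigma_1$ and $\wt\Sigma_2=\wt\psi(\wt\Sigma_1)$ both miss all the summands. So by Lemma~\ref{lem:stage}, applied to $\Psi_\theta^{-1}$, the surface $\Sigma^j:=\Psi_{\theta_j}(\wt\Sigma_1)$ misses the summands at sites outside $E_0$. We may thus regard it as a surface in $Z_0$. For the same reason, the $j$th stage gives an isotopy from $\Sigma^{j-1}$ to $\Sigma^j$ in $Z_j$.

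By the two observations, all the $\Sigma^j$ are isotopic in $Z_0\# NH$. In particular, $\Sigma^{-1}=\wt\Sigma_1$ and $\Sigma^r=\wt\Sigma_2$ are isotopic in $\wt X$ after $c|E_0|+N=n$ stabilisations. Placing one summand in each sheet, we obtain the required cover of $X\# H$.
\end{proof}

Galvin-Orson-Powell \cite{GOP} prove that topologically isotopic smooth surfaces in a compact, orientable $4$-manifold are stably smoothly isotopic if each component is trivial in $H_2(X,\partial X;\Z/2)$, or if $\pi_1(X)$ is a free product of classical knot groups. This gives the following.

\begin{cor}
Let $X$ be as in Theorem~\ref{thm:isotopy}, and let $\Sigma_1,\Sigma_2\subset X$ be compact, smooth, proper surfaces which are topologically isotopic. Suppose that each component of $\Sigma_1$ is trivial in $H_2(X,\partial X;\Z/2)$, or that $\pi_1(X)$ is a free product of classical knot groups. Then the preimages of $\Sigma_1$ and $\Sigma_2$ are smoothly isotopic in some finite cover of $X\# H$.\qed
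\end{cor}

\subsection{Diffeomorphisms}

For diffeomorphisms, moving the summands needs more care.

\begin{lem}\label{lem:distribution}
Let $h$ be a diffeomorphism of a compact, connected, smooth, orientable $4$-manifold, which is the identity near the boundary and near a non-empty finite family of disjoint balls. Suppose that $h$ has a lift to the universal cover which fixes all lifts of these balls. Distribute $k$ copies of $H$ among the balls, and extend $h$ by the identity. Then whether the extension is smoothly isotopic to the identity does not depend on the distribution.
\end{lem}

\begin{proof}
Join the first ball to the others by disjoint arcs. By the hypothesis on the lift, $h$ preserves the homotopy class of each arc relative to its ends. Homotopic families of arcs in a $4$-manifold are isotopic. So after an isotopy relative to the balls, $h$ fixes the arcs pointwise. It then acts on the normal bundle of each arc by a loop in $SO(3)$. We can make these loops null-homotopic by composing $h$ with Dehn twists along spheres parallel to the boundaries of the other balls.

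These twists do not change the isotopy class of any of the extensions. Indeed, the rotation of $S^3$ in one coordinate plane extends to a circle action on a punctured sum of any number of copies of $H$: rotate one factor of each $S^2\times S^2$, and take the sums at fixed points.

We may therefore assume that $h$ is the identity on a connected open set containing all the balls. Any two extensions are then conjugate, by a diffeomorphism supported in this set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:isotopy}(ii)]
Apply Section~\ref{sbs:stages} to $\psi:=f\#\Id_{cH}$, choosing the lifts of the summands inside one lift of the ball fixed by $f$. On the universal cover, $\Psi_1$ commutes with the deck transformations. So for some fixed $z\in\pi$, it carries the summands at each site $x$ identically to those at site $xz$. It is also homotopic to the identity. Since summands at different sites carry orthogonal unimodular subspaces of the second homology, we must have $z=1$. Thus $\wt\psi$ is the identity near all the summands.

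By Lemma~\ref{lem:stage}, $\Psi_{\theta_j}$ descends to a diffeomorphism $h_j$ of $Z_0$ which is the identity near the slots at sites outside $E_0$. The same reasoning on the universal cover shows that $h_j$ and these slots satisfy the hypotheses of Lemma~\ref{lem:distribution}. Call $h_j$ \emph{trivial} if its extension over $N$ copies of $H$, distributed among these slots, is smoothly isotopic to the identity.

The map $h_{-1}=\Id$ is trivial. To compare $h_{j-1}$ with $h_j$, put one summand in each slot of $(E_j\sm E_0)\times[c]$, and put the remaining summands in a slot at a site outside $E_j$. By Lemma~\ref{lem:stage}, the $j$th stage descends to an isotopy of $Z_j$ which fixes that slot, and hence to an isotopy between the two extensions. By induction, $h_r$ is trivial.

Now $h_r$ is the extension of a lift $\wt f\colon\wt X\to\wt X$ over $c|E_0|$ copies of $H$. So an extension of $\wt f$ over $n$ copies of $H$ is smoothly isotopic to the identity. By Lemma~\ref{lem:distribution}, applied to $\wt f$ and all the slots, we may take one copy at each site. That extension is a lift of $f\#\Id_H$.
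\end{proof}

\section{Application to the classification of smooth structures}\label{sec:structures}

Let $\mathscr{S}$ and $\mathscr{S}'$ be smooth structures on $X$ which agree near the boundary. Following \cite[\S6]{Gal}, we call them \emph{pseudo-isotopic} if $\Id\colon X_{\mathscr{S}}\to X_{\mathscr{S}'}$ is pseudo-smoothable. If $X$ is already smooth, then by (1) and (2) of Section~\ref{sec:homeos} there is a well-defined map
\[
\mathcal{S}_H(X)\longrightarrow H^3(X,\partial X;\Z/2),\qquad \mathscr{S}\longmapsto\cs(\Id\colon X\to X_{\mathscr{S}}).
\]
An $H$-summand lifts to every cover. So by (4), these maps are compatible with pulling back to finite covers, and they induce the map in Theorem~\ref{thm:structures}.

\begin{proof}[Proof of Theorem~\ref{thm:structures}]
Let $\wt X$ be a finite cover and let $\eta\in H^3(\wt X,\partial\wt X;\Z/2)$. Since $\wt X$ has an $H$-summand, Theorem~\ref{thm:galvin} gives a self-homeomorphism $f$ of $\wt X$ with $\cs(f)=\eta$. The pullback of the smooth structure along $f$ has an $H$-summand and maps to $\eta$. This proves surjectivity.

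Suppose that two elements of the limit have the same image. On some finite cover $\wt X$, they are represented by structures $\mathscr{S}$ and $\mathscr{S}'$ with the same invariant. By (2), the homeomorphism $\Id\colon\wt X_{\mathscr{S}}\to\wt X_{\mathscr{S}'}$ has vanishing Casson-Sullivan invariant. Both manifolds have an $H$-summand, and their fundamental group does not have property $(\tau)$. By Theorem~\ref{thm:virtual}, the pullbacks of $\mathscr{S}$ and $\mathscr{S}'$ to a further finite cover are pseudo-isotopic. This proves injectivity.
\end{proof}

\begin{rmk}
By Poincar\'e duality, the limit in Theorem~\ref{thm:structures} is the limit of the groups $H_1(\Gamma;\Z/2)$ under transfer, as $\Gamma$ runs over the subgroups of finite index in $\pi_1(X)$. So it depends only on the fundamental group. For $\pi_1(X)\cong\Z$ there are exactly two virtual classes of smooth structures with an $H$-summand. For $\pi_1(X)\cong\Z^m$ with $m\geq2$ there is exactly one.
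\end{rmk}

\end{document}
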